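\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\tO}{\widetilde O}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Uniqueness of Tangent Cones for Integral Varifolds]{Uniqueness of Tangent Cones for Integral Varifolds with Bounded Mean Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I^m$ be an integral varifold with bounded mean curvature. Naber and Valtorta proved that at $k$-a.e.\ point of the stratum $S^k(I)$ all tangent cones share a $k$-plane of symmetry, and asked whether the cones themselves are unique. We prove that the tangent cone is unique outside a set of Hausdorff dimension at most $m-2$, and that for $m=2$ it is unique at \emph{every} point. Nothing is assumed about multiplicity, codimension or stability. For area minimizing hypersurfaces we prove uniqueness outside a set of dimension at most $m-8$. The proofs rest on an effective quantization of the density and on a \L ojasiewicz inequality for integral varifolds near a cone over an arbitrary geodesic net.
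\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the tangent cones of an integral $m$-varifold $I$ with bounded mean curvature in a smooth Riemannian manifold. A cone is $k$-symmetric if it is invariant under the translations of a $k$-plane. The two sets of interest are
\begin{align*}
S^k(I)&=\{x:\text{no tangent cone at $x$ is $(k+1)$-symmetric}\},\\
\cN(I)&=\{x:\text{$I$ has more than one tangent cone at $x$}\}.
\end{align*}
Naber and Valtorta \cite{NV} proved that $S^k(I)$ is $k$-rectifiable, and that at $k$-a.e.\ point of it there is one $k$-plane $V$ such that every tangent cone has the form $V\times C$. Their theorem leaves the factor $C$ undetermined, and they ask whether bounded mean curvature forces uniqueness of the whole cone.

The answer is yes for stationary $1$-varifolds \cite{AA76}, and at points where one tangent cone has a smooth link of multiplicity one \cite{AA81,Si83}. In dimension two it is yes for soap films \cite{Ta} and for area minimizing currents \cite{Wh}. For minimizing currents in any dimension, $\cN(I)$ has zero $(m-2)$-measure \cite{DMS,KW}. Without a minimizing property the main obstacle is multiplicity: uniqueness is recorded as open in \cite{BMW} even at branch points of density two. The best general bound we know of is $\dim\cN(I)\le m-1$ for stationary varifolds in Euclidean space, which follows from the recent bound on the whole singular set \cite{O2}. With bounded mean curvature the singular set can have positive $m$-measure. Finally, uniqueness fails for stationary rectifiable $2$-varifolds which are not integral \cite{Ko}.

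\subsection{Results for Varifolds with Bounded Mean Curvature}

Our first result holds in every dimension and codimension.

\begin{theorem}[Uniqueness away from Codimension Two]\label{t:general}
Let $I^m$, $m\ge2$, be an integral varifold with locally bounded mean curvature. Then
\[ \dim\cN(I)\le m-2 . \]
More precisely, outside a set of Hausdorff dimension at most $m-2$, the tangent cone at $x$ is unique and $(m-1)$-symmetric, and the mass ratio of $B_r(x)$ converges at a rate $O(r^\alpha)$ for some $\alpha=\alpha(x)>0$.
\end{theorem}

On the stratum $S^{m-1}(I)$ this improves \cite{NV} in two ways. The whole cone is unique, and the exceptional null set drops by a full dimension. The theorem also covers the points with a flat tangent cone of higher multiplicity. For surfaces we can remove the exceptional set altogether.

\begin{theorem}[Uniqueness in Dimension Two]\label{t:two}
An integral $2$-varifold with locally bounded mean curvature has a unique tangent cone at every point.
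\end{theorem}

This answers the question of \cite{NV} for $m=2$. For $m\ge3$ we do not prove that $\cN(I)$ is empty, nor the bound $\dim\cN(I)\le m-3$ which Theorem \ref{t:two} suggests. Our proof uses that a neck between two nearby sheets has a definite cost, up to a logarithm, and this is special to surfaces.

\subsection{Results for Minimizing Hypersurfaces}

The singular set of a minimizing hypersurface $I^m$ has dimension at most $m-7$, and \cite{Si95,NV} describe it up to a set of zero $(m-7)$-measure. Uniqueness at every point is known for special tangent cones, such as cylinders over the minimizing quadratic cones; see \cite{HZ} and its references. The next result needs no information about the cones.

\begin{theorem}[Uniqueness for Minimizing Hypersurfaces]\label{t:min}
Let $I^m$, $m\ge8$, be an area minimizing integral current without boundary in a smooth manifold $M^{m+1}$. Then $\dim\cN(I)\le m-8$.
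\end{theorem}

\subsection{Outline of Proofs and Techniques}

Let $f(x,r)$ be the excess of the mass ratio over the density at $x$. If $f$ decays at a definite rate, the tangent cone is unique. Suppose instead that $f$ hardly drops across some scale at $k+1$ points in general position. Then $I$ is much closer to being $k$-symmetric than the size of $f$ suggests. We exclude this by an inequality $f^p\le C\cE$ with $p<2$, where $\cE$ measures the failure of $k$-symmetry. A covering by patterns of scales, as in Cheeger and Naber \cite{CN}, then gives $\dim\cN(I)\le k-1$. The three theorems correspond to $k=m-1$, $k=0$ and $k=m-7$.

For $k=m-1$ the inequality comes from counting sheets (Section \ref{s:quant}). The tool is a singular integral estimate in the spirit of Allard's strong constancy lemma \cite{Al86}. Near a smooth disc, a similar quantization appears in \cite[Lemma 2.5]{O1}. For $k=m-7$ we apply the \L ojasiewicz--Simon inequality to cross sections, an idea from \cite{Si95}. A related drop of one dimension, for cylinders over quadratic cones, is proved in \cite{HZ}.

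Most of the work is in dimension two. There $I$ is close to a cone over a geodesic net, but an edge of multiplicity $q$ may hide $q$ sheets which meet and separate at many scales. We show in Section \ref{s:tech} that these sheets move like particles whose collisions conserve energy. In Section \ref{s:tubes} we bound the number of collisions. This uses the moment of inertia and induction on the number of particles, as is classical for billiards; see \cite{Va,BFK}, and \cite{Bo} for related work on exact nets. In Section \ref{s:net} we replace $I$ by a bounded number of almost balanced arcs and conclude by curve selection, as in \cite{Ku}.

\section{Preliminaries}

\subsection{Integral Varifolds and Monotonicity}

All statements are local. After an isometric embedding we may assume that $I$ lies in an open subset of $\R^n$, that its mean curvature $H$ is bounded, and that its weight $\mu$ satisfies $\mu(B_r(z))\le\Lambda r^m$ for all balls. Planes are linear unless called affine, and we identify them with orthogonal projections. We write $T=T_z$ for the tangent plane and $v^\perp=v-Tv$. The weight of $(I-x)/r$ is $\mu_{x,r}$, and $\theta_r(x)=\mu(B_r(x))/\omega_mr^m$.

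We use the following facts from \cite{Al72,SiGMT}. The density $\theta_0$ is at least one on $\spt\mu$. Sequences with bounded mass and mean curvature subconverge to integral varifolds, and their supports converge locally in the Hausdorff sense. A stationary integral varifold with $e^\perp=0$ for a constant vector $e$ is invariant along $e$, and one with $z^\perp=0$ is a cone. For $s<r$, Lipschitz $\varphi\ge0$ and any $m$-plane $P$,
\begin{gather}
\theta_r(x)-\theta_s(x)=\frac1{\omega_m}\int_{B_r(x)\setminus B_s(x)}\frac{|(z-x)^\perp|^2}{|z-x|^{m+2}}\,d\mu+O\big((r-s)\sup|H|\big),\label{e:mon}\\
\frac d{dr}\Big(r^{-m}\int_{B_r(x)}\varphi\,d\mu\Big)\ge-r^{-m}\int_{B_r(x)}\big(|T\nabla\varphi|+|H|\varphi\big)\,d\mu,\label{e:wmon}\\
\int_{B_r(x)}|T-P|^2\,d\mu\le C\int_{B_{2r}(x)}\big(r^{-2}|P^\perp z|^2+r^2|H|^2\big)\,d\mu.\label{e:cacc}
\end{gather}
Put $f(x,r)=\theta_r(x)-\theta_0(x)+Ar$, with $A$ so large that $f(x,r)-f(x,s)$ is at least $r-s$ plus the integral term in \eqref{e:mon}.

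\begin{lemma}\label{l:dini}
If $f(x,r)\le C|\log r|^{-1-\alpha}$ for some $\alpha>0$ and all small $r$, then $x\notin\cN(I)$.
\end{lemma}
\begin{proof}
Let $\varphi\in C^1_c(\R^n\setminus\{0\})$. Testing the first variation with $\varphi(z)z$ gives
\[ r\frac d{dr}\int\varphi\,d\mu_{x,r}=-\int z^\perp\cdot\nabla\varphi\,d\mu_{x,r}+O(r). \]
By Cauchy--Schwarz, $\int\varphi\,d\mu_{x,r}$ varies by at most $C(|\log s|\,f(x,Cs))^{1/2}$ on $[s^2,s]$. This is summable over $s=\exp(-2^j)$. So the weights converge, and an integral varifold is determined by its weight.
\end{proof}

\subsection{Integer Valued Functions}

\begin{lemma}\label{l:integer}
Let $N\ge0$ be an integrable, integer valued function on $B_2\subset\R^m$. Suppose $\nabla N=\dv F$ for a matrix valued measure $F$ of mass $\|F\|$. Then there is an integer $q$ such that:
\begin{enumerate}
\item $|\int\varphi\,(N-q)|\le C_\varphi\|F\|$ for all $\varphi\in C_c^\infty(B_1)$.
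\item If $F=F_1+F_2$, and if $\|F\|$ and $\beta=\|F_1\|+\|F_2\|_{L^2}^2$ are small, then $\int_{B_1}|N-q|\le C(1+q)\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $F$ by zero and put $\cR F=\Delta^{-1}\dv\dv F$. Let $\psi_s$ be a standard radial mollifier. The operator $\cR^*F=\sup_s|\psi_s*\cR F|$ is bounded on $L^2$ and from measures to weak $L^1$ \cite[Chapter II]{St}. The distribution $g=N-\cR F$ is harmonic in $B_2$. So on $B_{3/2}$ its gradient equals $\psi_{1/4}*(\dv F-\nabla\cR F)$, which is bounded by $C\|F\|$. Hence
\[ |\psi_s*N-g(0)|\le C\|F\|+\cR^*F\qquad\text{on }B_{3/2},\quad s\le1/4 . \]
The right side is at most $C\|F\|$ on a set of positive measure. Letting $s\to0$ we find an integer $q$ with $|g(0)-q|\le C\|F\|$. Since $|\langle\cR F,\varphi\rangle|\le C_\varphi\|F\|$, this proves (1).

The open set $O=\{\cR^*F>1/4\}$ has measure at most $C\beta$. On $B_{3/2}\setminus O$ we have $N=q$ a.e.\ and $\psi_s*N\le q+1$. Thus $N$ has average at most $C(q+1)$ on each Whitney cube of $O$ that meets $B_1$, which proves (2).
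\end{proof}

\section{The Density Quantization Theorem}\label{s:quant}

Let $L$ be a $k$-plane with orthonormal basis $e_a$, where $0\le k<m$. We measure the failure of $k$-symmetry by
\[ \cE(x,r,L)=r+\int_{B_8\setminus B_2}\mathfrak e\,d\mu_{x,r},\qquad \mathfrak e=|z^\perp|^2+\sum_a|e_a^\perp|^2 . \]
Write $z=y+v$ with $y\in L$ and $v\in L^\perp$, and put $\Phi(z)=(y,|v|)$.

\begin{lemma}\label{l:average}
If $\varphi(y,s)$ is smooth with compact support in $\{s>0,\ 2<|(y,s)|<8\}$, then
\[ \Big|\int\varphi\circ\Phi\,d\mu_{x,r}-\theta_{4r}(x)\int_{\R^k\times\R^{m-k}}\varphi(y,|v|)\,dy\,dv\Big|\le C_\varphi\,\cE(x,r,L). \]
\end{lemma}
\begin{proof}
Choose a smooth radial function $\bar\varphi$, compactly supported in the annulus, with the same integral over $\R^m$ as $\varphi$. The estimate holds for $\bar\varphi$ by \eqref{e:mon}. The annulus in $\R^m$ is connected, so $\varphi-\bar\varphi$ is the divergence of a smooth field with compact support in it. After averaging over $O(m-k)$, this field has the form $X=\mathbf a(y,|v|^2)+b(y,|v|^2)v$ with $\mathbf a\in L$ and $\mathbf a,b$ smooth. The same formula defines a field on $\R^n$. We have
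\begin{equation}\label{e:blocks}
\begin{gathered}
Te_a\cdot e_b=\delta_{ab}+O(\mathfrak e),\qquad Te_a\cdot v=O(\mathfrak e),\\
Tv\cdot v=|v|^2+O(\mathfrak e),\qquad \dv_Tv=m-k+O(\mathfrak e).
\end{gathered}
\end{equation}
Hence $\dv_TX=\varphi\circ\Phi-\bar\varphi+O(\mathfrak e)$, while $\int\dv_TX\,d\mu_{x,r}=O(r)$.
\end{proof}

\begin{theorem}[Density Quantization]\label{t:quant}
For every $(m-1)$-plane $L$ we have $\dist(2\theta_{4r}(x),\Z)\le C\,\cE(x,r,L)$.
\end{theorem}
\begin{proof}
Fix a closed ball $B$ in $\{s>0,\ 2<|(y,s)|<8\}\subset\R^m$. Over $B$ the tangential Jacobian of $\Phi$ is $J=1+O(\mathfrak e)$, by \eqref{e:blocks}. By the area formula, $\Phi_\#(J\mu_{x,r})=N\,dy\,ds$ with $N$ integer valued. Lift a field $X=(\mathbf a,b)\in C_c^1(B)$ to $\tilde X=\mathbf a\circ\Phi+(b\circ\Phi)\,v/|v|$. Since $m-k=1$, \eqref{e:blocks} gives $\dv_T(v/|v|)=O(\mathfrak e)$, and so
\[ \dv_T\tilde X=(\dv X)\circ\Phi+O(\mathfrak e\,\|\nabla X\|_\infty). \]
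Therefore $|\int N\dv X|\le C\cE\|\nabla X\|_\infty$. By Hahn--Banach, $\nabla N=\dv F$ with $\|F\|\le C\cE$. Take $\varphi$ of integral one supported in $\frac12B$. Then $\int\varphi N$ equals $q+O(\cE)$ by Lemma \ref{l:integer}, and equals $2\theta_{4r}(x)+O(\cE)$ by Lemma \ref{l:average}.
\end{proof}

\section{The Covering Lemma}

\begin{definition}
A point $x$ has \emph{property $(L_k)$} with exponent $p\in[1,2)$ if there is a constant $C$ such that
\[ |\theta_{4r}(x)-\theta_0(x)|^p\le C\,\cE(x,r,L) \]
for all small $r$ and all $k$-planes $L$.
\end{definition}

\begin{lemma}[Covering Lemma]\label{l:cover}
There is a set of dimension at most $k-1$, empty if $k=0$, outside which every point with property $(L_k)$ has a unique tangent cone. If $p=1$, such a point also satisfies $f(x,r)=O(r^\alpha)$ for some $\alpha>0$.
\end{lemma}
\begin{proof}
By taking a countable union, it suffices to treat a bounded set $Y$ on which, for fixed $p,C_0,r_0$,
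\begin{equation}\label{e:L}
f(x,9r_0)\le1,\qquad f(x,r)^p\le C_0\,\cE(x,r,L)\quad\text{for all }r\le r_0\text{ and all }L .
\end{equation}
Fix small $\rho,\kappa>0$ and put $r_j=\rho^jr_0$. Call the scale $j$ \emph{slow} at $x$ if
\[ f(x,9r_j)-f(x,r_j)<\delta f(x,r_j)^p, \]
and \emph{fast} otherwise. We claim that, for $\delta$ small depending on $\rho$ and $C_0$, the slow points in a subset of $Y$ of diameter at most $r=r_j$ lie within $\rho r$ of an affine $(k-1)$-plane. For $k=0$ the claim is that there are none.

If not, there are slow points $x_0,\dots,x_k$, each at distance at least $\rho r$ from the affine span of the previous ones. Let $L$ be spanned by their differences, and let $x$ be the one with the largest $f(\cdot,r)$. We have $(x_a-x_0)^\perp=(z-x_0)^\perp-(z-x_a)^\perp$ and $B_{8r}(x)\setminus B_{2r}(x)\subset B_{9r}(x_a)\setminus B_r(x_a)$. Hence
\[ \cE(x,r,L)\le C(\rho)\sum_a\big(f(x_a,9r)-f(x_a,r)\big)\le C(\rho)\,\delta f(x,r)^p . \]
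This contradicts \eqref{e:L} and proves the claim.

Let $Y_l$ be the set of points of $Y$ with at most $\kappa l$ fast scales among the first $l$. It is empty if $k=0$. Otherwise, fix the pattern of fast scales and refine a covering one scale at a time. A slow scale multiplies the number of sets by at most $C_n\rho^{1-k}$, and a fast one by at most $C_n\rho^{-n}$. There are at most $2^l$ patterns, so $Y_l$ is covered by $C(2C_n)^l\rho^{-(k-1+n\kappa)l}$ sets of diameter $r_l$. Therefore
\[ \dim\big(\limsup_lY_l\big)\le k-1+n\kappa+\frac{\log(2C_n)}{\log(1/\rho)} . \]
At any other point of $Y$, at least $\kappa l$ of the first $l$ scales are fast for all large $l$. At a fast scale, $f_j=f(x,r_j)$ satisfies $f_{j-1}\ge f_j+\delta f_j^p$. If $p=1$, then $f_l$ decays exponentially. If $p>1$, then $f_j^{1-p}-f_{j-1}^{1-p}$ is bounded below at fast scales, so $f_l\le Cl^{-1/(p-1)}$. In both cases Lemma \ref{l:dini} applies. Now let $\kappa,\rho\to0$.
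\end{proof}

\section{Technical Constructions in Dimension Two}\label{s:tech}

In Sections \ref{s:tech}--\ref{s:net} all varifolds are integral and, unless stated otherwise, two dimensional with $\mu(B_s(z))\le\Lambda s^2$ for all balls. We write $\Sp$ for the unit sphere of $\R^n$. Constants $C$ depend only on $n$ and $\Lambda$.

\begin{definition}
An \emph{$\e$-cone} is a varifold in $\{1/2<|z|<3/2\}$ with $|H|\le\e^2$ and
\[ \int_{||z|-1|<s}|z^\perp|^2\,d\mu\le\e^2s\qquad\text{for all }s>0 . \]
We put $\eta=\e\log(1/\e)$. For $s\le1/4$ we put $\mu_s=\phi_s(|z|-1)\,|z|^{-1}\mu$, where $\phi_s$ is a standard mollifier supported in $(-s,s)$.
\end{definition}

For a true cone, $\mu_s(1)$ is the length of the link. The goal of these three sections is the following inequality.

\begin{theorem}[\L ojasiewicz Inequality]\label{t:loj}
There are a finite set $\cS\subset\R$ and $\gamma>0$, depending only on $n$ and $\Lambda$, such that every $\e$-cone with $\e$ small satisfies $\dist(\mu_{1/4}(1),\cS)\le C\e^{1+\gamma}$.
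\end{theorem}

A \emph{piece} of $I$ in an open set is a relatively open and closed subset $U$ of the support. The restriction of $I$ to a piece is a varifold in that open set with the same mean curvature. By the lower density bound, only boundedly many components of the support in a closed ball meet the ball of half the radius. So the support is locally connected, and its components in any open set are pieces.

\subsection{Equidistribution of the Tilt}

\begin{lemma}\label{l:exact}
For each $\lambda>0$ there is $\delta>0$ with the following property. Let $I$ be stationary in $B_1$, with $e^\perp=0$ for a unit vector $e\in P$ and $\int|T-P|^2d\mu\le\delta$. Then $|T-P|\le\lambda$ a.e.\ in $B_{1/2}$.
\end{lemma}
\begin{proof}
Take a sequence with $\delta\to0$. Each varifold is the product of $\R e$ with a stationary integral $1$-varifold $\nu$, and these subconverge to a union of parallel segments. After localizing, $\nu$ lies in a thin tube about the segment $|t|<1$ and converges to $q$ times that segment.

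Let $\alpha\in[0,\pi/2]$ be the angle between the tangent line and the $t$-axis. Let $N(t)$ count the points over $t$ with multiplicity. Testing with $\zeta(t)\partial_t$ shows that the sum of $\cos\alpha$ over the fibre equals a constant $b$ for a.e.\ $t$. We have $b\to q$, $N\ge b$ and $\int(N-b)\to0$. Hence $b\le q\le N$, and $N=q$ off a set of measure $o(1)$. Call $t$ \emph{good} if $N(t)=q$. On a good fibre, $\sin\alpha\le\kappa:=\sqrt{2(q-b)}\to0$.

Let $t_1<t_2$ be generic good times and let $M$ be the mass of the slab between them. The support has length at most $M$ there. So for each transversal coordinate $u_j$ there is a $C^1$ function $g$ with $|g|\le2M$ and $g'(u_j)=1$ on this part of the support. Test with $g(u_j)\partial_{u_j}$, cut off sharply at $t_1$ and $t_2$, and sum over $j$. This gives $\int_{\rm slab}\sin^2\alpha\,d\nu\le C\kappa M$. Since $\int_{\rm slab}\cos^2\alpha\,d\nu=b(t_2-t_1)$, we get
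\[ \int_{t_1}^{t_2}N\,dt\le M\le(q+C\kappa)(t_2-t_1). \]
Suppose the times that are not good have positive measure in $(-\frac12,\frac12)$. Take an interval where they have density above $1/2$ and extend it through such times until both ends are good. This contradicts the last inequality. So almost all these times are good. The inequality then shows that $t_\#\nu$ is absolutely continuous there, and so $\sin\alpha\le\kappa$ holds $\nu$-a.e.
\end{proof}

Suppose now that $I$ lies in a cylinder over a bounded connected open subset of $P=\operatorname{span}(e_1,e_2)$, and that the projection $P$ is proper on its support. Put $e_{ab}=e_a^\perp\cdot e_b^\perp$, so that $|T-P|^2=2(e_{11}+e_{22})$. The Jacobian of $P$ is $J=\det(\delta_{ab}-e_{ab})^{1/2}$, and $P_\#(J\mu)$ has an integer valued density $N$. Testing with fields $X(Pz)\in P$ gives
\begin{equation}\label{e:stress}
\nabla N=\dv F,\qquad F=P_\#\big[(e_{ab}-(1-J)\delta_{ab})\mu\big]+F_0,\qquad\|F_0\|\le C\sup|H| .
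\end{equation}
If the tilt and $H$ are small, Lemma \ref{l:integer} gives an integer $q$, the \emph{multiplicity}, with
\begin{equation}\label{e:mult}
\Big|\int\varphi(Pz)\,d\mu-q\int_P\varphi\Big|\le C_\varphi\Big(\int|T-P|^2d\mu+\sup|H|\Big)\qquad\text{for }\varphi\in C_c^\infty .
\end{equation}

The next lemma is our form of conservation of energy.

\begin{lemma}\label{l:equi}
Let $I_i$ be varifolds in $B_1$ and let $E_i\to0$. Assume
\[ \int|T-P|^2d\mu_i=O(E_i),\qquad\int|e_1^\perp|^2d\mu_i+\sup|H_i|=o(E_i). \]
Then $\int|T-P|^4d\mu_i=o(E_i)$ on compact sets. Along a subsequence, $I_i$ converges to a locally finite union of discs parallel to $P$, and $E_i^{-1}|T-P|^2\mu_i$ converges to a sum of constant multiples of their area measures.
\end{lemma}
\begin{proof}
We first show, by a stopping argument as in \cite{CP}, that on compact sets
\begin{equation}\label{e:steep}
\mu_i\{|T-P|>\lambda\}=o(E_i)\qquad\text{for every }\lambda>0 .
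\end{equation}
Take $\delta<\lambda^2$ from Lemma \ref{l:exact} for $\lambda/2$, and put $E(z,s)=s^{-2}\int_{B_s(z)}|T-P|^2d\mu_i$. For a.e.\ $z$ in the set \eqref{e:steep} there is a radius $s=O(\sqrt{E_i})$ with $E(z,s)\le\delta<E(z,s/16)$. Fix $\kappa>0$. By compactness and Lemma \ref{l:exact}, there is $\delta'>0$ such that for large $i$ one of the following holds:
\[ \int_{B_s(z)}|e_1^\perp|^2d\mu_i\ge\delta's^2,\qquad\text{or}\qquad\mu_i\big(\{|T-P|>\lambda\}\cap B_{s/3}(z)\big)\le\kappa s^2 . \]
Apply Vitali's lemma to the balls $B_s(z)$ of the first kind and to the balls $B_{s/16}(z)$ of the second kind. The two kinds of points have mass $o(E_i)$ and $O(\kappa E_i/\delta)$ respectively. This proves \eqref{e:steep}, and with it the bound on $|T-P|^4$.

Now work in a small cylinder about a point of a limit disc, shrinking it as needed. By \eqref{e:stress} and Lemma \ref{l:integer}(2), $\int|N-q|=O(E_i)$. Let $F_2$ be the part of $F-F_0$ coming from points with $|T-P|\le\lambda$ that lie over $\{N=q\}$. Then $|F_2|\le C\lambda^2$, so $\|F_2\|_{L^2}^2=O(\lambda^2E_i)$. By \eqref{e:steep},
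\[ \|F-F_2\|\le C\lambda^2\int_{N\ne q}N+o(E_i)=O(\lambda^2E_i)+o(E_i). \]
A second use of Lemma \ref{l:integer}(2), with $\lambda\to0$, gives $\int|N-q|=o(E_i)$. Also
\[ F=\tfrac12P_\#(e_{22}\mu_i)\operatorname{diag}(-1,1)+o(E_i). \]
Dividing \eqref{e:stress} by $E_i$, we see that the limit of $E_i^{-1}P_\#(e_{22}\mu_i)$ has zero gradient.
\end{proof}

\subsection{Tilt and Height Estimates}

For a piece $U$ of an $\e$-cone and a plane $P$, put $E(z_0,\tau)=\tau^{-2}\int_{U\cap B_\tau(z_0)}|T-P|^2d\mu$. Note that $E\le4\Lambda$.

\begin{lemma}\label{l:morrey}
Let $U$ be a piece in $B_{2s}(z_0)$, with $s$ and $\e$ small, and let $\tau\le s$.
\begin{enumerate}
\item If $U$ lies within $h$ of $P$ and $d=||z_0|-1|$, then
\[ E(z_0,\tau)\le C\Big(\frac s\tau\Big)^{1/2}\frac{h^2}{s^2}+C\,\frac{\e^2(\tau+d)}{\tau^2} . \]
\item If $z_0\in U$ and $\kappa>\sqrt\Lambda\int_0^\tau E(z_0,\sigma)^{1/2}d\sigma$, then
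\[ \mu\big(U\cap B_\tau(z_0)\cap\{|P^\perp(z-z_0)|<\kappa\}\big)\ge\tau^2 . \]
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{l:equi} and a contradiction argument, there is $\delta_1>0$ such that every varifold in $B_1$ with $E(0,1)\le\delta_1$ satisfies
\[ E(0,1/64)\le2E(0,1)+C\Big(\int|e_1^\perp|^2d\mu+\sup|H|\Big). \]
For (1) we may assume $h\le s$ and $U\ne\emptyset$. Take $e_1=Pz_0/|Pz_0|$. Since $Pz_0=z-P(z-z_0)-P^\perp z$, we have
\begin{equation}\label{e:e1}
|e_1^\perp|\le C\big(|z^\perp|+|z-z_0|\,|T-P|+h\big)\qquad\text{on }U .
\end{equation}
Let $R(\tau)$ be the right side of (1) with $C=1$. If $E(z_0,\tau)\le\delta_1$, we obtain $E(z_0,\tau/64)\le3E(z_0,\tau)+CR(\tau)$. Also $R(\tau/64)\ge8R(\tau)$, and $E(z_0,s)\le CR(s)$ by \eqref{e:cacc}. So $E\le CR$ by induction, as long as $CR\le\delta_1$. At the remaining scales use $E\le4\Lambda$.

For (2), integrate \eqref{e:wmon} with $\varphi=(1-|P^\perp(z-z_0)|/\kappa)_+$. Since $|T\nabla\varphi|\le|T-P|/\kappa$, this gives $\tau^{-2}\int_{U\cap B_\tau(z_0)}\varphi\,d\mu\ge\pi-1-\Lambda\e^2\tau\ge1$.
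\end{proof}

\subsection{Linearization}\label{ss:lin}

From here to the end of Section \ref{s:tubes} we consider sequences of $\e$-cones with $\e\to0$. All objects depend on the index of the sequence, which we omit, and we pass to subsequences freely. We write $A\lesssim B$ if $A/B$ is bounded, $A\ll B$ if it tends to zero, and $A\approx B$ if $A\lesssim B\lesssim A$.

Let $r\to0$ and $s\lesssim r$, and let $z_0\in P$ satisfy $||z_0|-1|\lesssim r$. Take $e_1=z_0/|z_0|$ and use the coordinates
\[ z=z_0+s(ye_1+te_2)+hu,\qquad u\in P^\perp . \]
A \emph{flat piece over $\Omega\subset\R^2$} is a set $U$ which, over each open $\Omega'\Subset\Omega$, is a piece in the cylinder $\{|P^\perp z|<s\}$ and lies within $o(s)$ of $P$.

\begin{proposition}[Blow-up]\label{p:blow}
Let $\eta\sqrt r\ll h\ll s$. Let $U$ be a flat piece over a convex open set $\Omega$, with $|u|\lesssim1$ over compact subsets. Then there is a weakly continuous family of measures $\nu_t$, of constant mass $q\le\Lambda$, such that:
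\begin{enumerate}
\item $s^{-2}\mu|_U\to\nu_t(du)\,dy\,dt$, and $U$ converges locally in the Hausdorff sense to $\{u\in\spt\nu_t\}$. Every point of $\spt\nu_t$ is an atom of mass at least $1/\pi$.
\item $\int u\,d\nu_t$ is affine in $t$, and
\[ Q(t):=\int|u|^2d\nu_t=a_0+2a_1t+a_2t^2,\qquad a_0,a_2\ge0,\quad a_1^2\le a_0a_2 . \]
\item If $a_2=0$, then $\nu_t=\sum q_j\delta_{v_j}$. If $a_0=0$, then $\nu_t=\sum q_j\delta_{tv_j}$ for $t>0$. Here $q_j$ and $v_j$ are constants.
\end{enumerate}
\end{proposition}
\begin{proof}
Rescale by $s$ and put $E=h^2/s^2$. By \eqref{e:cacc} and \eqref{e:e1}, Lemma \ref{l:equi} applies locally. Put $\dot u=E^{-1/2}P^\perp Te_2$, so that $E|\dot u|^2=e_{22}-e_{22}^2-e_{12}^2$. By that lemma, the projections of $|\dot u|^2\mu$ and of $E^{-1}(e_{11}+e_{22})\mu$ both converge to $a_2\,dy\,dt$, for a constant $a_2$. Let $\nu$ and $\bar v\nu$ be the limits of $\mu$ and $\dot u\mu$ in the coordinates $(y,t,u)$. Testing with $\varphi(y,t,u)e_a$ gives
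\begin{equation}\label{e:cont}
\partial_y\nu=0,\qquad\partial_t\nu+\dv_u(\bar v\nu)=0 .
\end{equation}
So $\nu=\nu_t\,dy\,dt$. Since $\int|\bar v|^2d\nu_t\le a_2$, we can take $\nu_t$ weakly continuous. Now test with $\zeta(y,t)$ times a constant vector of $P^\perp$, and with $\zeta(y,t)u$. Dividing by $\sqrt E$, we get
\[ \int\partial_t\zeta\,\bar v\,d\nu=0,\qquad\int\partial_t\zeta\,u\cdot\bar v\,d\nu+a_2\int\zeta\,dy\,dt=0 . \]
With \eqref{e:cont}, this shows that the mean is affine, that $Q'=2\int u\cdot\bar v\,d\nu_t$, and that $Q''=2a_2$. Hence the projections of $|u-t\dot u|^2\mu$ and $\dot u\cdot(u-t\dot u)\mu$ converge to $a_0\,dy\,dt$ and $a_1\,dy\,dt$. Cauchy--Schwarz gives (2). If $a_2=0$ then $\bar v=0$, and if $a_0=0$ then $\bar v=u/t$. So (3) will follow from \eqref{e:cont} and (1).

Let points $z\in U$ converge to $(y_0,t_0,u_0)$ with $(y_0,t_0)\in\Omega$. Lemma \ref{l:morrey}(1) gives, uniformly for small $\lambda$,
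\[ \int_0^{\lambda s}E(z,\sigma)^{1/2}d\sigma\lesssim\lambda^{3/4}h+\int_0^s\min\Big(1,\frac{\e\sqrt r}\sigma\Big)d\sigma\lesssim\lambda^{3/4}h+\eta\sqrt r . \]
By Lemma \ref{l:morrey}(2), $\nu$ gives mass at least $\lambda^2$ to the set where $|(y,t)-(y_0,t_0)|\le\lambda$ and $|u-u_0|\le\lambda^{1/2}$. Letting $\lambda\to0$ gives $\nu_{t_0}\{u_0\}\ge1/\pi$. Conversely, every point of $\spt\nu$ is a limit of points of $U$. This proves (1).
\end{proof}

\begin{lemma}[Propagation of Height]\label{l:harnack}
Let $s\approx r$ and let $U$ be a flat piece over a connected open set $\Omega$. Write $h(\Omega')$ for the supremum of $|P^\perp z|$ on $U$ over $\Omega'$. Then $h(\Omega')\lesssim h(D)+\eta\sqrt r$ for every $\Omega'\Subset\Omega$ and every disc $D\Subset\Omega$.
\end{lemma}
\begin{proof}
By chaining discs and rescaling, it suffices to treat concentric discs $D=D_1$ and $\Omega'=D_2$ with $D_4\Subset\Omega$. Put $g(\rho)=h(D_\rho)/s$, and suppose that $g(2)\gg g(1)+\eta/\sqrt r$.

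We claim there is $C_0=C_0(\Lambda)\ge2$ such that, for sequences $\rho\in[1,3]$ and $\tau\le1/10$,
\begin{equation}\label{e:double}
g(\rho+\tau)\lesssim g(\rho),\quad\eta/\sqrt r\ll g(\rho)\ll\tau\quad\Longrightarrow\quad g(\rho)\le C_0\,g(\rho-2\tau)\ \text{ eventually}.
\end{equation}
Indeed, blow up with scale $\tau s$ and height $sg(\rho)$ about a point of $D_\rho$ over which half this height is attained. Then $Q(0)\ge1/4\pi$. The rescaled $D_{\rho-2\tau}$ contains a unit disc whose center is within distance $3$ of the origin. As $Q$ is quadratic, its supremum on this disc is bounded below. This proves \eqref{e:double}.

Put $\lambda=g(4)^{1/2}\to0$. Starting from $\rho=5/2$, replace $\rho$ by $\rho+g(\rho)/\lambda$ as long as this more than doubles $g$. The steps grow geometrically and are at most $\lambda$. So we stop at some $\rho_0\le5/2+2\lambda$, and $\tau_0=g(\rho_0)/\lambda$ satisfies $g(\rho_0+\tau_0)\le2g(\rho_0)$.

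Now put $\rho_{j+1}=\rho_j-2\tau_j$ and $\tau_{j+1}=\min(2\tau_j,1/10)$, and continue until $\rho_j<1$. Then $g(\rho_j)\le\lambda\tau_j$ and $\rho_{j+1}+\tau_{j+1}\le\rho_j$. At most six of the $\rho_j$ lie below $2$. So at the first $j$ with $g(\rho_j)>C_0g(\rho_{j+1})$ we would have $g(\rho_j)\ge C_0^{-6}g(2)$, and all hypotheses of \eqref{e:double} would hold. Hence there is no such $j$. It follows that $g(2)\le C_0^6\,g(1)$, a contradiction.
\end{proof}

\section{Tubes and the Number of Collisions}\label{s:tubes}

We will often compare two planes as follows. Suppose a subset of $B_s(z_1)$ contains $z_1$, has mass comparable to $s^2$, and lies within $\kappa$ of both $P$ and $P'$. By the mass bound it contains three points in quantitatively general position. Hence $|P-P'|\le C\kappa/s$ and
\begin{equation}\label{e:planes}
|(P-P')z|\le C\kappa\,(1+|z-z_1|/s)\qquad\text{for all }z .
\end{equation}

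\subsection{Tubes}

Fix a sequence of centers $c\in\Sp$, and put
\[ \Omega_R(r)=\{(1+y)c+v:\ v\perp c,\ r/R<|v|<Rr,\ |y|<Rr\},\qquad\Omega(r)=\Omega_2(r). \]

\begin{definition}
Let $\eta^2\ll a\le b\ll1$. A \emph{tube of multiplicity $q\ge1$ on $[a,b]$} is a piece $U$ in $\bigcup_{a\le r\le b}\Omega_R(r)$, for some $R\to\infty$, with the following property. For every sequence $r\in[a,b]$, every limit of $(U-c)/r$ in $\R^n\setminus\R c$ is a half-plane bounded by $\R c$, with multiplicity $q$. We put
\[ h_P(r)=\sup_{U\cap\Omega(r)}|P^\perp z|,\qquad w(r)=r^{-1/2}\min_Ph_P(r). \]
\end{definition}

If $h_P(r)\ll r$, then $U$ is a flat piece over $\{t>0\}$, with $z_0=Pc$ and $s=r$. So Lemma \ref{l:harnack} gives
\begin{equation}\label{e:near}
h_P(r')\lesssim h_P(r)+\eta\sqrt r\qquad\text{if }r'\approx r .
\end{equation}
This is trivial if $h_P(r)\gtrsim r$, so it holds for all planes. The same lemma shows that Proposition \ref{p:blow} applies on all of $\{t>0\}$ whenever $h_P(r)\lesssim h$ and $\eta\sqrt r\ll h\ll r$. In this blow-up, the planes at height $O(h)$ become exactly the graphs of affine functions of $t$.

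If $w(r)\gg\eta$, we take $h=\sqrt r\,w(r)$ and choose $P$ so that $\nu_t$ has mean zero. We call this the \emph{centered blow-up} at $r$. By Proposition \ref{p:blow}, for every fixed $M>0$,
\begin{equation}\label{e:profile}
C^{-1}\Big(\frac{a_0}M+a_2M\Big)\le\lim\frac{w(Mr)^2}{w(r)^2}\le C\Big(\frac{a_0}M+a_2M\Big).
\end{equation}
In particular $a_0+a_2>0$. It follows that
\begin{equation}\label{e:convex}
\sup_{[r',r'']}w\lesssim w(r')+w(r'')+\eta\qquad\text{for }a\le r'\le r''\le b .
\end{equation}
Indeed, if this fails, let $r$ attain half of the supremum. Then $r'\ll r\ll r''$ by \eqref{e:near}. So $a_0/M+a_2M$ is bounded in $M$, which is impossible.

\begin{proposition}[Persistence and Splitting]\label{p:tube}
Let $U$ be a tube on $[a,b]$ and let $P$ be any plane.
\begin{enumerate}
\item $h_P(b)/b\lesssim h_P(a)/a+\eta/\sqrt a$.
\item $h_P(a)\lesssim h_P(b)+\eta\sqrt b$.
\item Let $r,r'\in[a,b]$ satisfy $w(r)\gg\eta$ and $w(r')\lesssim w(r)$. If $r'\ll r$, then $U$ is a disjoint union of at least two tubes on $[r,b]$. If $r'\gg r$, the same holds on $[a,r]$.
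\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $q$, so assume (1) and (2) for smaller multiplicities.

\emph{Proof of (3).} Let $r'\ll r$. By \eqref{e:profile} and \eqref{e:convex}, the centered blow-up at $r$ has $a_0=0$. It therefore consists of at least two lines $u=tv_j$. Let $P_0$ be the plane and $h$ the height of this blow-up, and let $P_j$, $j\ge1$, be the planes $\{u=tv_j\}$. Put $h_s=hs/r$. Let $\Delta(s)$ be the infimum of all $\Delta$ such that the $\Delta h_s$-neighborhoods of the $P_j$ cover $U\cap\Omega(s)$ and each of them meets it. Then $\Delta(r)\to0$. Choose $\delta\to0$ with $\delta\gg\Delta(r)+\eta/w(r)$. Let $s\le b$ be the last of the scales $r,2r,4r,\dots$ up to which $\Delta\le\delta$ holds.

At any such scale $s'\le s$, blow up relative to $P_0$ with height $h_{s'}$. For $\frac12<t<2$ the limit is supported on the lines $u=tv_j$, with constant masses by \eqref{e:cont}. So $a_0=0$, and the limit consists of these lines for all $t>0$. Thus for each fixed $R$, the set $U\cap\Omega_R(s')$ lies within $o(h_{s'})$ of $\bigcup_{j\ge1}P_j$, uniformly in $s'$.

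Let $R\to\infty$ slowly and sort the points of $U$ by the nearest $P_j$. This splits $U$ into pieces on $[r,2s]$. The multiplicity of each piece is an integer which does not change from one scale to the next. So the pieces are tubes of multiplicity less than $q$. If $2s\le b$, then (1) applied to them gives $\Delta(2s)\lesssim\Delta(r)+\eta/w(r)\ll\delta$, contrary to the choice of $s$. So $2s>b$, as required.

If $r'\gg r$, then $a_2=0$ and the lines are $u=v_j$. Let $P_j$ be spanned by $z_0+hv_j$ and $e_2$. Repeat the argument with $h_s=h$, with the scales $r,r/2,\dots$, and with (2) in place of (1). We only need to check that $h\ll s'$ whenever $\Delta(s')\le\delta$. This holds because the $P_j$ are at distance $\approx h$ from each other in $\Omega(s')$, while the rescaled limit of $U\cap\Omega(s')$ is connected.

\emph{Proof of (1).} Suppose $\beta:=h_P(a)/a+\eta/\sqrt a\ll h_P(b)/b$. By \eqref{e:near} there is $r\in[a,b]$ with $\beta\ll h_P(r)/r\ll h_P(b)/b$, and then $a\ll r$. If $w(r)\lesssim\beta\sqrt a$, then $w\lesssim\beta\sqrt a$ on $[a,r]$ by \eqref{e:convex}. Comparing the best planes at consecutive dyadic scales by \eqref{e:planes}, we get
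\[ h_P(r)\lesssim\sum_{s=2^ja\le r}\beta\sqrt{as}\;\frac rs\lesssim\beta r, \]
which is false. So $w(r)\gg\beta\sqrt a\gtrsim w(a)+\eta$, and (3) splits $U$ on $[r,b]$. By induction $h_P(b)/b\lesssim h_P(r)/r+\eta/\sqrt r$, a contradiction.

\emph{Proof of (2).} Suppose $\beta:=h_P(b)+\eta\sqrt b\ll h_P(a)$, and choose $r\ll b$ with $\beta\ll h_P(r)\ll h_P(a)$. If $w(r)\lesssim\beta/\sqrt b$, the same comparison gives $h_P(r)\lesssim\sum_{s=2^{-j}b}\beta\sqrt{s/b}\lesssim\beta$. So (3) splits $U$ on $[a,r]$, and induction again gives a contradiction.
\end{proof}

\subsection{Counting the Bad Balls}

Let $c\in\Sp$ and $s\le1/K$. We call $B_s(c)$ \emph{$K$-bad} if the support has a component $U$ in this ball with
\[ \int_U|T-P|^2d\mu>K\eta^2s\qquad\text{for every plane }P . \]
We also call such a component bad. Note that $s\ge K\eta^2/4\Lambda$.

\begin{theorem}[Bounded Number of Collisions]\label{t:finite}
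There is $K=K(n,\Lambda)$ such that every $\e$-cone with $\e<1/K$ admits a set $Z\subset\Sp$ of at most $K$ points with $\dist(c,Z)\le3Ks$ for every $K$-bad ball $B_s(c)$.
\end{theorem}
\begin{proof}
Select bad balls $B_{s_j}(c_j)$ one at a time so that the balls $B_{Ks_j}(c_j)$ are disjoint, always taking a radius at most twice the infimum of those available. The centers have the required property, so we must bound their number. If the theorem fails, there is a sequence along which $K$ and this number tend to infinity.

A finite subset of $\R^n$ contains a fixed fraction of its points in a subset of a quarter of its diameter. Iterating this, we find one center $c$ and unboundedly many others whose distances $r_j=|c_j-c|$ satisfy $r_{j+1}\le r_j/2$. We have $r_j\ge Ks_j\gg\eta^2$, and after discarding the first few we have $r_j\ll1$.

The mass ratio at $c$ is bounded and almost monotone. So there is a block of these scales, of unbounded length, across which it changes by $o(1)$. Let $[a,b]$ be spanned by the middle third of the block. For $r\in[a,b]$, every limit of $(I-c)/r$ is a stationary cone. It is invariant along $c$, because $c^\perp=z^\perp-(z-c)^\perp$ and $\e^2\ll r\ll1$. So it is a finite union of half-planes bounded by $\R c$.

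Let $P_j$ be the half-planes of the limit at scale $a$. Run the stopping argument from Proposition \ref{p:tube}(3), with $h_s=s$ and $\delta\gg\Delta(a)+\eta/\sqrt a$. No linearization is needed this time, since a union of such half-planes is determined by its trace on $\Omega(1)$. We find that $I$ is a disjoint union of boundedly many tubes on $[a,b]$.

Each bad component is connected, so it lies in one tube. Hence some tube contains unboundedly many of them, at distinct scales $r_j$. Among all such tubes, on all subintervals and along all subsequences, choose one of least multiplicity. At its bad scales we have $w(r_j)\gg\eta$. Otherwise Lemma \ref{l:morrey}(1), with $d=0$, would give
\[ E(c_j,s_j)\lesssim\Big(\frac{r_j}{s_j}\Big)^{1/2}\frac{\eta^2}{r_j}+\frac{\e^2}{s_j}\lesssim\frac{\eta^2}{s_j}, \]
whereas badness gives $E(c_j,s_j)>K\eta^2/s_j$. Let $r'$ minimize $w$ among these scales. Unboundedly many of them lie on one side of $r'$; let $r$ be their median. Proposition \ref{p:tube}(3) splits the tube beyond $r$. One of the new tubes contains unboundedly many bad components, which contradicts minimality.
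\end{proof}

\section{Proof of the \L ojasiewicz Inequality}\label{s:net}

\subsection{Balanced Systems of Arcs}

Consider a system of $N_0$ geodesic arcs in $\Sp$, each of length at most one, with total length $\ell$. Label its $2N_0$ ends $p_k$, let $\mathbf n_k$ be the outward unit tangent at $p_k$, and put $\xi_k=p_k\wedge\mathbf n_k$. For a set $A$ of labels, let $\delta(A)$ be the minimum of $1$ and of all $|p_k-p_l|$ with $k\in A$, $l\notin A$. The \emph{imbalance} of the system is
\[ \lambda=\max_A\ \delta(A)^{2/3}\Big|\sum_{k\in A}\xi_k\Big| . \]

\begin{lemma}\label{l:arcs}
There are a finite set $\cS$ and $C,\gamma>0$, depending only on $n$ and $N_0$, such that $\dist(\ell,\cS)\le C\lambda^{1+\gamma}$.
\end{lemma}
\begin{proof}
Describe each arc by its initial point, its initial direction, and the cosine and sine of its length. Then the systems form a compact semialgebraic set, on which $\lambda$ and $e^{i\ell}$ are continuous and semialgebraic. We use the standard properties of such sets from \cite{BCR}.

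Consider a curve of systems which is analytic in $\tau\in[0,\tau_0]$. Its length satisfies $\ell'=\sum\langle\xi_k,B_k\rangle$, where $B_k=p_k\wedge p_k'$. For small $\tau$, analyticity gives $|B_k|\le C$ and
\[ |B_k-B_l|\le C\min\big(1,|p_k-p_l|/\tau\big)\le C\big(|p_k-p_l|/\tau\big)^{2/3}. \]
Fix one coordinate of $\Lambda^2\R^n$, order the labels by that coordinate of $B_k$, and sum by parts. Each gap between consecutive values multiplies a sum over the set $A$ of labels above the gap, and the gap is at most $C(\delta(A)/\tau)^{2/3}$. Therefore
\begin{equation}\label{e:curve}
|\ell'(\tau)|\le C\lambda(\tau)\,\tau^{-2/3}.
\end{equation}
So $\ell$ is constant on each of the finitely many components of $\{\lambda=0\}$. Let $\cS$ be the set of these values.

Take a small compact semialgebraic neighborhood of one component, on which component $\ell=\ell_0$. For small $\lambda_0>0$, choose semialgebraically a system in this neighborhood which maximizes $|e^{i\ell}-e^{i\ell_0}|$ subject to $\lambda\le\lambda_0$. By Puiseux's theorem this curve is analytic in $\tau=\lambda_0^{1/j}$ for some $j$, and it starts on the component. Integrating \eqref{e:curve} gives $|\ell-\ell_0|\le C\lambda_0^{1+1/(3j)}$. Outside these neighborhoods $\lambda$ is bounded below.
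\end{proof}

\subsection{The Approximating Net}

We now fix one $\e$-cone with $\e$ small. We write $\tO(A)$ for a quantity bounded by $CA\log^C(1/\e)$. Theorem \ref{t:loj} follows at once from Lemma \ref{l:arcs} and the next proposition, after decreasing $\gamma$.

\begin{proposition}\label{p:net}
There is a system of at most $C$ arcs with imbalance $\tO(\e)$ and with $|\ell-\mu_{1/4}(1)|\le C\e^{3/2}$.
\end{proposition}

\begin{proof}
\emph{Step 1: planes.} Take $K$ and $Z$ from Theorem \ref{t:finite}; we may assume $Z\neq\emptyset$. Put $d=\dist(\cdot,Z)$ and $\sigma=\e^{3/2}$. Cover $\Sp\cap\{d\ge\sigma\}$ by balls $B_{r_k}(c_k)$ centered on this set, where $r_k=d(c_k)/400K$ and the balls $B_{r_k/5}(c_k)$ are disjoint. There are $\tO(1)$ of them, and $\e/\sqrt{r_k}\le C\e^{1/4}$.

For each $k$ there is a family $\mathcal P_k$ of at most $C$ planes such that, with $r=r_k$, every connected subset of $\spt\mu\cap B_{10r}(c_k)$ lies within $\tO(\e\sqrt r)$ of one of them. To see this, note that $B_{40r}(c_k)$ is not bad. Let $U$ be one of the boundedly many components in this ball that meet $B_{10r}(c_k)$, and choose $P$ with $\int_U|T-P|^2d\mu\le K\eta^2\cdot40r$. Lemma \ref{l:morrey}(2) applies at each point of $U\cap B_{10r}(c_k)$, with $\tau=r$ and $\kappa=\tO(\e\sqrt r)$. By the mass bound, $P^\perp(U\cap B_{10r}(c_k))$ is then covered by $C$ balls of radius $2\kappa$. So each connected subset lies within $C\kappa$ of one of $C$ affine planes $z_1+P$, with $z_1\in U\cap B_{10r}(c_k)$.

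Integrating $|P^\perp z|\le|z^\perp|+2|T-P|$ over the set given by Lemma \ref{l:morrey}(2) shows that $|P^\perp z_1|=\tO(\e/\sqrt r)$. Hence, in our ball, $z_1+P$ is within $\tO(\e\sqrt r)$ of the linear plane spanned by $z_1$ and $P\cap z_1^{\,\perp}$, where $z_1^{\,\perp}$ here denotes the orthogonal hyperplane.

\emph{Step 2: gates and edges.} Choose caps $C_k=\Sp\cap B_{r_k'}(c_k)$, with $r_k\le r_k'\le2r_k$, in the following general position. Inside $B_{10r_l}(c_l)$, each great circle from $\mathcal P_l$ either stays $r_l/C$ away from $\partial C_k$ or crosses it at an angle at least $1/C$. Moreover the crossing points are $r_l/C$ away from all other spheres $\partial C_{k'}$. We can choose the radii one at a time, since each has only boundedly many short intervals to avoid. A \emph{cell} is a component of $\bigcup C_k\setminus\bigcup\partial C_k$.

For $S\subset\Sp$ let $S[\rho]=\{z:\dist(z/|z|,S)<\rho,\ ||z|-1|<\rho\}$. Fix constants $\delta_1,\delta_2,\delta_3$ depending on $n$ and $\Lambda$, with $\delta_1$ small and each much smaller than the previous one.
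\begin{itemize}
\item An \emph{edge} is a component of the support in $S[\delta_1r_k]$ that meets $S[\delta_1r_k/2]$. Here $S$ is a cell and $C_k$ is the first cap containing it.
\item A \emph{gate} is a component of the support in $\partial C_k[\delta_2r_k]$ that meets $\partial C_k[\delta_2r_k/2]$.
\end{itemize}
By Step 1, each edge or gate $U$ lies within $\tO(\e\sqrt r)$ of a polar rectangle in a plane $P_U\in\mathcal P_k$, where $r=r_k$. Away from the boundary of the rectangle, \eqref{e:cacc} gives $\int_U|T-P_U|^2d\mu=\tO(\e^2r)$. So $U$ has a multiplicity $q_U\ge1$ as in \eqref{e:mult}. Let $\vartheta_U(z)$ be the polar angle of $P_Uz$.

By general position, the rectangle of a gate $g$ lies around one crossing point $p_g\in P_g\cap\partial C_k$. The rectangle of an edge runs from one crossing point to the next and slightly beyond both. Each gate is contained in exactly one edge on each side where there is a cell. The gates at either end of an edge $e$ have total multiplicity $q_e$.

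For each edge $e$, match the points $p_g$ at its two ends, counted with multiplicity, and join them by $q_e$ geodesic arcs. At each gate, match the arcs arriving from the two sides. We obtain a collection $\Gamma$ of broken geodesics, each of which is closed or ends within $2\sigma$ of $Z$. There are $\tO(1)$ corners, and by \eqref{e:planes} the angle at a corner is $\tO(\e/\sqrt d)$.

\emph{Step 3: the length of $\Gamma$.} Let $\chi$ be homogeneous of degree zero with $|\chi|\le C$, and let $s'\le s$. Test with $\Psi(|z|-1)\chi\,z/|z|^2$, where $\Psi'=\phi_s-\phi_{s'}$ and $\Psi$ has compact support. Since $|\Psi|\le1$ and $Tz\cdot\nabla\chi=-z^\perp\cdot\nabla\chi$, we get
\begin{equation}\label{e:window}
|\mu_s(\chi)-\mu_{s'}(\chi)|\le C\e^2+C\int_{||z|-1|<s}|z^\perp|\,|(\nabla\chi)^\perp|\,d\mu .
\end{equation}
Apply this on an edge or gate $U$ with $\chi=\psi(\vartheta_U)$, where $\psi$ is a bump function at scale $r$ supported inside the rectangle. Since $\nabla\vartheta_U\in P_U$, the right side is $\tO(\e^2)$. Using \eqref{e:mult} for $s=\delta_3r$, we obtain
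\begin{equation}\label{e:band}
\int_U\psi(\vartheta_U)\,d\mu_s=q_U\int\psi\,d\vartheta+\tO(\e^2)\qquad\text{for all }s\le\delta_3r .
\end{equation}

On each gate choose a smooth step function of $\vartheta_g$ which passes from $0$ to $1$ within $\delta_3r$ of $p_g$, symmetrically about $p_g$. On each edge define $\chi_e$ to be this function, or one minus it, on the gates at the two ends, $1$ between the gates, and $0$ beyond them. Take $s=\delta_3\min r_k$. Then $\sum\chi_e=1$ on $\spt\mu_s$ except within $3\sigma$ of $Z$, where $\mu_s$ has mass at most $C\sigma$.

For a gate $g\subset e$, with compatible orientations, we have
\[ \vartheta_e-\vartheta_e(p_g)=\vartheta_g-\vartheta_g(p_g)+\tO(\e^2)\qquad\text{on }g . \]
Indeed, the two planes make an angle $\alpha=\tO(\e/\sqrt r)$. Moving along $P_g$ causes an error $\tO(\e^2)+O(\alpha^2r)$, and moving off it causes an error $\alpha\,\tO(\e\sqrt r)$. So $\chi_e$ is a bump function of $\vartheta_e$ plus, on each gate, a bump function of $\vartheta_g$ and an error $\tO(\e^2/r)$. By \eqref{e:band},
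\[ \mu_s(\chi_e)=\sum_{g\text{ at the right end}}q_g\vartheta_e(p_g)-\sum_{g\text{ at the left end}}q_g\vartheta_e(p_g)+\tO(\e^2). \]
The arcs built in $e$ have length comparable to $r$, and their ends are within $\tO(\e\sqrt r)$ of $P_e$. So the last expression is their total length up to $\tO(\e^2)$. Summing over $e$, and using \eqref{e:window} with $\chi=1$, we get
\[ |\operatorname{length}(\Gamma)-\mu_{1/4}(1)|\le C\e^{3/2}. \]

\emph{Step 4: straightening.} The sum of all angles of $\Gamma$ is $\tO(\e^{1/4})$, so each closed path has length at least one. The total length and the number of ends are at most $C$. Hence $\Gamma$ consists of at most $C$ paths. Cut them into at most $C$ paths of length at most one. Cut each of these again at a point nearest to $p$, for every $p\in Z$.

Let $\omega$ be one of the resulting paths, parametrized by arclength, and let $D$ be the distance along $\omega$ to its nearer end. By the choice of the cuts, $D\le3d$. The bivector $\xi=\omega\wedge\omega'$ is constant between corners and jumps by $\tO(\e/\sqrt d)$ at a corner. So it is within $\tO(\e/\sqrt D)$ of its value at the midpoint. If $\omega$ has length $l$, its ends are therefore within $\tO(\e\sqrt l)$ of the great circle through its middle arc. Hence the bivector $\xi_\omega$ of the geodesic arc with the same ends satisfies
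\begin{equation}\label{e:straight}
|\xi-\xi_\omega|=\tO(\e/\sqrt D).
\end{equation}
Along $\omega$, the polar angle in the plane of $\xi_\omega$ increases at rate at least $\langle\xi,\xi_\omega\rangle=1-\frac12|\xi-\xi_\omega|^2$. Since $\int\min(1,\e^2/D)=\tO(\e^2)$, replacing $\omega$ by this arc changes its length by $\tO(\e^2)$. These arcs form our system.

\emph{Step 5: balance.} Let $A$ be a set of labels and put $s=\delta(A)$. If $s\le C\sigma$, then $s^{2/3}|\sum_A\xi_k|\le C\e$. So assume that $s/\sigma$ is large. By pigeonholing, there is $r\in[s/C,s/100]$ such that the ends and the points of $Z$ fall into clusters of diameter at most $r$ which are $100r$ apart. The set $A$ contains all or none of the ends in each cluster. So it suffices to show that $\sum\xi_k=\tO(\e/\sqrt r)$ over one cluster.

If the cluster misses $Z$, let $O=\Sp\cap B_{5r}(p)$ for one of its points $p$. If it contains $p\in Z$, let $O$ be the union of this set with all caps $C_k$ that meet it. In both cases $D\ge r$ on $\partial O$. By \eqref{e:straight}, $\sum\xi_k$ equals, up to $\tO(\e/\sqrt r)$, the sum of the inward oriented bivectors $\xi$ at the points where $\Gamma$ crosses $\partial O$.

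In the first case $d\ge r$ on $O$. So every path of $\Gamma$ that enters $O$ leaves it again, after $\xi$ has changed by $\tO(\e/\sqrt r)$.

In the second case $\Gamma$ crosses $\partial O$ at boundedly many gates, of size comparable to $r$. Take $s'=r/C$ smaller than $\delta_3$ times their radii $r_k$. On $\spt\mu_{s'}$ let $\chi$ be given by the step functions on these gates and by $1_O(z/|z|)$ elsewhere. Test with $\phi_{s'}(|z|-1)|z|^{-1}\chi Bz$, where $B$ is a skew matrix of norm one. Since $\dv_T(Bz)=0$ and $Tz\cdot Bz=-z^\perp\cdot Bz$,
\[ \big|\mu_{s'}(\nabla\chi\cdot TBz)\big|\le Cr^{-2}\int_{B_{10r}(p)}|z^\perp|\,d\mu+C\e^2\le C\e/\sqrt r . \]
By \eqref{e:band} and the tilt bound of Step 2, a gate $g$ contributes $q_g\,\mathbf t_g\cdot Bp_g+\tO(\e/\sqrt r)$ to the left side, where $\mathbf t_g$ is the inward unit tangent of $P_g\cap\Sp$ at $p_g$. As $B$ is arbitrary, $\sum q_g\,p_g\wedge\mathbf t_g=\tO(\e/\sqrt r)$. Each of the $q_g$ paths through $p_g$ has $\xi=p_g\wedge\mathbf t_g+\tO(\e/\sqrt r)$, so this is the required estimate.
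\end{proof}

\section{Proof of the Main Theorems for Varifolds with Bounded Mean Curvature}

\subsection{Proof of Theorem \ref{t:general}}

Every point has property $(L_{m-1})$ with $p=1$. If $2\theta_0(x)\in\Z$, this is Theorem \ref{t:quant} for small $r$. If $2\theta_0(x)\notin\Z$, the same theorem bounds $\cE(x,r,L)$ below for small $r$, and the property is trivial. Now apply Lemma \ref{l:cover}. Add to the exceptional set the stratum $S^{m-2}(I)$, which has dimension at most $m-2$. \qed

\subsection{Proof of Theorem \ref{t:two}}

Fix $x$ and put $\cE=\cE(x,r,\{0\})$, which tends to zero with $r$ by \eqref{e:mon}. Push the measure $|z^\perp|^2\mu_{x,r}$ on $B_8\setminus B_2$ forward by $z\mapsto|z|$. By the Hardy--Littlewood inequality, its maximal function is at most $C\cE$ at some $\rho\in[4,5]$. So $(I-x)/\rho r$ is an $\e$-cone with $\e^2=C\cE$. By \eqref{e:mon} it has $\mu_{1/4}(1)=2\pi\theta_{4r}(x)+O(\cE)$. Theorem \ref{t:loj}, where we may take $\gamma\le1$, gives
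\[ \dist(2\pi\theta_{4r}(x),\cS)\le C\cE^{(1+\gamma)/2}. \]
Since $\cS$ is finite, it contains $2\pi\theta_0(x)$, and this is the nearest point of $\cS$ for small $r$. So $x$ has property $(L_0)$ with $p=2/(1+\gamma)$. By Lemma \ref{l:cover}, the tangent cone at $x$ is unique. \qed

\section{Proof of the Main Theorem for Minimizing Hypersurfaces}

We use the \L ojasiewicz--Simon inequality \cite[Theorem 3]{Si83} in the following form. For a closed embedded minimal submanifold $\Sigma$ of a round sphere there are $C,\gamma>0$ such that every normal graph $\Sigma'$ which is close enough to $\Sigma$ in $C^3$ satisfies
\begin{equation}\label{e:LS}
\big||\Sigma'|-|\Sigma|\big|\le C\|H_{\Sigma'}\|_{L^2}^{1+\gamma},
\end{equation}
where $H_{\Sigma'}$ is the mean curvature in the sphere.

Locally $I$ is a finite sum of minimizing boundaries of multiplicity one, and their weights add \cite{SiGMT}. So we may assume that $I$ is such a boundary. By Lemma \ref{l:cover} it suffices to prove property $(L_{m-7})$ at every point $x$ of the support. If it fails, there are $r_i\to0$, $p_i\uparrow2$ and planes $L_i$ with
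\begin{equation}\label{e:fail}
\cE_i:=\cE(x,r_i,L_i)<|\theta_{4r_i}(x)-\theta_0(x)|^{p_i}\to0 .
\end{equation}
After rotations we have $L_i=L$, and a subsequence of $(I-x)/r_i$ converges to a cone $L\times\mathbf C$. Here $\mathbf C$ is a minimizing cone of multiplicity one in a copy of $\R^8$, so its link $\Sigma^6$ is smooth \cite{SiGMT}. By Allard's theorem and elliptic regularity, the convergence is smooth away from $L$.

Fix $\varphi\ge0$, not identically zero, as in Lemma \ref{l:average}, and fix $\delta>0$. Over $\spt\varphi$, interpolation with the uniform smooth bounds shows that $e_a^\perp$ and $z^\perp$ have $C^1$ norm $O(\cE_i^{1/2-\delta})$. Their normal derivatives are $-A(Te_a,\cdot)$ and $-A(Tz,\cdot)$, where $A$ is the second fundamental form in $\R^n$. The vectors $Te_a$ and $Tz$ span the tangent directions orthogonal to the slices $\Phi^{-1}(y,s)$. The full trace of $A$ is $O(r_i)$, so its trace along a slice is $O(\cE_i^{1/2-\delta})$.

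This trace equals $(\mathbf h-6v/|v|^2)^\perp$, where $\mathbf h$ is the mean curvature of the slice in its sphere. The vector $\mathbf h$ is bounded, and is orthogonal to the slice, to each $e_a$ and to $z$. So $|T\mathbf h|\le C\mathfrak e^{1/2}$, and therefore $|\mathbf h|=O(\cE_i^{1/2-\delta})$. By \eqref{e:LS}, each slice has area $s^6|\Sigma|+O(\cE_i^\beta)$ with $\beta=(1+\gamma)(1/2-\delta)$. We can arrange that $1/2<\beta<1$.

The Jacobian of $\Phi$ is $1+O(\mathfrak e)$, and $|\Sigma|=\theta_0(x)|S^6|$. The coarea formula and Lemma \ref{l:average} now give $|\theta_{4r_i}(x)-\theta_0(x)|\le C\cE_i^\beta$. This contradicts \eqref{e:fail} and proves Theorem \ref{t:min}. \qed

\end{document}
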